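# Domains of Attraction at the Edge of Repulsive Particle Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ particles on $\mathbb R$ in an external field, with a factor $\varphi(x_i-x_j)$ in the joint density for each pair. We assume that $-\log\varphi(t)$ has curvature of order $t^{-2}$ near the origin, but not that it is a logarithm plus a smooth function. Under an explicit convexity condition on the field, we prove that the largest particles have a nondegenerate joint limit law if and only if $\varphi$ is regularly varying at $0$. The limit is then the Airy$_\beta$ process, where $\beta$ is the index of variation, and the scale is exactly $N^{-2/3}$. Thus the Tracy–Widom laws are universal in this class, and no other joint limit occurs. We also give a necessary and sufficient condition for $N$-dependent interactions. Without any convexity, we prove universality at regular edges up to a random shift. The main step is an edge rigidity estimate in which the square root is replaced by the renewal function of a Lévy process.

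## 1. Introduction and Main Results

Götze and Venker [GV] and Venker [V] investigated the ensembles
$$P_{N,Q}^\varphi(x)=\frac1{Z_{N,Q}^\varphi}\prod_{i<j}\varphi(x_i-x_j)\,e^{-N\sum_jQ(x_j)},\qquad x\in\mathbb R^N,\tag{1}$$
guided by the idea that local statistics should see only the order of the zero of $\varphi$ at the origin. They confirmed this in the bulk for $\varphi(t)=|t|^\beta e^{-h(t)}$ with $h$ analytic. Kriecherbauer and Venker [KV] treated the edge for $\beta=2$, and compared their Tracy–Widom theorem with the central limit theorem. That comparison raises the two classical questions of a limit theory: which limit laws are possible, and what are their domains of attraction? We answer both for interactions of logarithmic strength.

Write $x_{(1)}>x_{(2)}>\cdots$ for the ordered particles. Convergence of random sequences always refers to finite-dimensional distributions. For $\varphi(t)=|t|^\beta$ and $Q(x)=\beta x^2/4$, the sequence $(N^{2/3}(x_{(j)}-2))_j$ converges to the Airy$_\beta$ process $(\mathfrak a_j)_j$. The law of $\mathfrak a_1$ is the Tracy–Widom distribution with parameter $\beta$ [RRV].

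We call an even function $\varphi$ *admissible* if it is positive and $C^2$ on $(0,\infty)$, if $(\log\varphi)''$ is bounded on $[1,\infty)$, and if
$$0<\liminf_{t\downarrow0}\,-t^2(\log\varphi)''(t)\le\limsup_{t\downarrow0}\,-t^2(\log\varphi)''(t)<\infty .\tag{2}$$
This forces $\varphi(0+)=0$, but the zero need not have an order. Put
$$\alpha_\varphi:=\sup_{t>0}\max\{(\log\varphi)''(t),0\},\qquad \alpha_Q:=\inf_{t\in\mathbb R}Q''(t).$$
If $\alpha_Q>\alpha_\varphi$, the functional $\int Q\,d\mu-\frac12\iint\log\varphi(s-t)\,d\mu(s)d\mu(t)$ has a unique minimizer $\mu$ among probability measures with finite second moment. Its support is a compact interval (see Sections 3 and 5), whose right endpoint we denote by $b$. Recall that $\varphi$ is *regularly varying at $0$ with index $\beta$* if $\varphi(at)/\varphi(a)\to t^\beta$ as $a\downarrow0$, for every $t>0$.

**Theorem 1.** *Let $\varphi$ be admissible and let $Q\in C^2(\mathbb R)$ satisfy $\alpha_Q>\alpha_\varphi$. The following are equivalent.*

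*(i) There are $a_N>0$ and $b_N\in\mathbb R$ such that $((x_{(j)}-b_N)/a_N)_j$ converges in distribution to a sequence whose first entry is not almost surely constant.*

*(ii) $\varphi$ is regularly varying at $0$, with some index $\beta>0$.*

*If they hold, then there is $c^*\in(0,\infty)$ with*
$$\mu([b-t,b])\sim\frac2{3\pi}(c^*t)^{3/2},\qquad t\downarrow0,\tag{3}$$
*and there are numbers $b_N\to b$ such that*
$$\big(c^*N^{2/3}(x_{(j)}-b_N)\big)_{j\ge1}\ \Longrightarrow\ \mathrm{Airy}_\beta .\tag{4}$$

**Remark 2.**

a) Near $0$ one may take $\varphi(t)=|t|^\beta e^{-|t|^a}$ with any $a>0$, or $\varphi(t)=|t|^\beta\,|\log|t||^a$ with any $a\in\mathbb R$. In contrast to sums of independent variables, the slowly varying factor does not enter the normalization. On the other hand, $\varphi(t)=t^2\exp(\varepsilon\sin\log|t|)$ has no edge limit, however small $\varepsilon>0$ is.

b) In [KV], $\beta=2$, the functions $h$ and $Q$ are even and analytic, and $\alpha_Q$ has to exceed a constant depending on $h$. For positive-definite $h$ this constant is $\sup(-h'')$. Since $\alpha_\varphi\le\sup(-h'')$ for all their $h$, the same constant suffices in general. If $\varphi$ is log-concave on $(0,\infty)$, every uniformly convex $Q$ is allowed.

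c) For $\varphi=|t|^\beta$, edge universality is due to [BEY, KRV, BFG], and [Be] treats several cuts. Small smooth many-body perturbations are covered by [FG]. In all of these works the singular part of the interaction is exactly a logarithm. A necessary and sufficient condition for the Tracy–Widom law is known for Wigner matrices [LY]. We know of no earlier such condition on an interaction.

d) Statement (i) concerns the joint law of the extreme particles, not the law of $x_{(1)}$ alone. Also, unlike [KV], we do not show that $b_N$ may be replaced by $b$.

Our second result shows that the relevant exponent is the one at distance $N^{-2/3}$, and not the order of the zero.

**Theorem 3.** *Let $Q\in C^2(\mathbb R)$ with $\alpha_Q>0$, and let $0<\lambda\le\Lambda$. Let $\varphi=\varphi_N$ in (1) be even, and positive and $C^2$ on $(0,\infty)$, with $\lambda\le-t^2(\log\varphi_N)''(t)\le\Lambda$ and $(\log\varphi_N)'(\infty)=0$.*

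*a) For suitable $b_N$, the variables $N^{2/3}(x_{(1)}-b_N)$ are tight and have no degenerate limit point.*

*b) Let $\beta>0$. There are $a_N>0$ and $b_N$ with $((x_{(j)}-b_N)/a_N)_j\Rightarrow\mathrm{Airy}_\beta$ if and only if*
$$\varphi_N(N^{-2/3}t)/\varphi_N(N^{-2/3})\to t^\beta\qquad\text{for all }t>0.\tag{5}$$

For example, $\varphi_N(t)=t^2/(|t|+N^{-5/6})$ repels quadratically at $0$ and at the bulk spacing $1/N$. Nevertheless its largest particle follows the Tracy–Widom law with $\beta=1$.

Finally we drop convexity altogether.

**Theorem 4.** *Let $\varphi$ be admissible and regularly varying at $0$ with index $\beta$. Let $Q$ be any $C^2$ function for which (1) is a probability density. Suppose that, in probability, $N^{-1}\sum_j\delta_{x_j}$ converges weakly to a probability measure $\mu$ and $x_{(1)}$ converges to $b:=\max\operatorname{supp}\mu$. Assume*
$$\mu(\{b\})=0,\qquad\int(b-t)^{-2}\,d\mu(t)=\infty.\tag{6}$$
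*Then (3) holds for some $c^*\in(0,\infty)$. For every small $\varepsilon>0$, (4) holds with random $b_N$ that depend only on $(x_{(j)})_{j>\varepsilon N}$. In particular,*
$$\big(c^*N^{2/3}(x_{(1)}-x_{(j)})\big)_j\Longrightarrow(\mathfrak a_1-\mathfrak a_j)_j .$$

**Remark 5.** The hypotheses of Theorem 4 are purely macroscopic. Convergence statements of this kind are obtained by large deviations in [BGK]. The support may have any number of components, and the energy functional need not be even locally strictly convex. Condition (6) excludes the multicritical edges, where the density vanishes like $(b-t)^{5/2}$ or faster.

Section 2 sets up the method and states the two analytic inputs. Section 3 proves rigidity, Section 4 studies the limit points of the edge process, and Section 5 deduces the three theorems. Appendix A contains the potential theory.

## 2. Outline of the Method

Fix $0<\lambda\le\Lambda$. Let $\mathcal G$ be the set of even functions $g$ on $\mathbb R\setminus\{0\}$, taken modulo constants, such that $g'$ is locally Lipschitz and
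$$g'(\infty)=0,\qquad\lambda\le t^2g''(t)\le\Lambda\quad\text{a.e.}$$
Then $\lambda\le-tg'(t)\le\Lambda$. The set $\mathcal G$ is compact under locally uniform convergence of $g'$ on $(0,\infty)$. It is invariant under the dilations $g\mapsto g(a\,\cdot)$, whose common fixed points are the functions $-\beta\log|t|$.

For admissible $\varphi$ and any $\varepsilon>0$ we can write, with suitable $\lambda,\Lambda$,
$$u:=-\log\varphi=g+h,\quad g\in\mathcal G\cap C^2,\quad h=0\text{ near }0,\quad h''\text{ bounded},\quad h''\ge-\alpha_\varphi-\varepsilon.\tag{7}$$
Indeed, take $g=u$ on a small interval $(0,t_0]$ with $u'(t_0)<0$. Continue $g''$ to a positive continuous function below $u''+\alpha_\varphi+\varepsilon$ which is eventually a multiple of $t^{-2}$ and has integral $-u'(t_0)$ over $[t_0,\infty)$. This is possible because $u''+\alpha_\varphi+\varepsilon\ge\varepsilon$.

We work in the coordinates $y_j=-N^{2/3}x_{(j)}$ and allow some particles to be frozen. Fix $A\ge1$. An *edge system* consists of an integer $n$, a function $g\in\mathcal G\cap C^2$, an even $h\in C^2(\mathbb R)$ with $h(0)=0$, a field $W\in C^2(\mathbb R)$, and at most $An$ fixed points $y_{n+1}\le y_{n+2}\le\cdots$. We require
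$$\sup|W''|+n\sup|h''|\le An^{-1/3},\qquad\inf W''-n\sup(h'')_-\ge A^{-1}n^{-1/3}.\tag{8}$$
Its law has density proportional to $e^{-H}$ on $\{y_1<\dots<y_n<y_{n+1}\}$, where
$$H(y)=\sum_{i<j\le n}(g+h)(y_i-y_j)+\sum_{i\le n}\Big(W(y_i)+\sum_{j>n}g(y_i-y_j)\Big).$$
If there are no fixed points, the last constraint is absent. The constants in $\lesssim$, $\asymp$ and $\mathcal O$, and a small exponent $\delta>0$, depend only on $\lambda,\Lambda,A$. They may change from line to line.

The operator $f\mapsto(g*f)''$ generates the symmetric Lévy process with Lévy measure $g''(t)\,dt$. Its exponent $\Psi(\xi)=\int(1-\cos\xi t)\,g''(t)\,dt$ lies between $\pi\lambda|\xi|$ and $\pi\Lambda|\xi|$. Let $v=v_g$ be the renewal function of its ladder height process. It is continuous, increasing and subadditive, vanishes on $(-\infty,0]$, and is determined by Fristedt's formula (see [GR, Section 3]):
$$\int_0^\infty e^{-sx}v(x)\,dx=\frac1{s\kappa(s)},\qquad\kappa(s)=\exp\Big(\frac1\pi\int_0^\infty\frac{\log\Psi(s\xi)}{1+\xi^2}\,d\xi\Big)\asymp\sqrt s.\tag{9}$$
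Put $\mathcal V(x)=\mathcal V_g(x)=\int_0^xv$ and $\gamma=\mathcal V^{-1}$. Since $v(x)\asymp1/\kappa(1/x)$ [Ber, Proposition III.1],
$$v(x)\asymp x^{1/2},\qquad\gamma(p)\asymp p^{2/3},\qquad p\gamma'(p)\asymp\gamma(p).\tag{10}$$
By (9), $\mathcal V_g(x)$ is continuous in $g\in\mathcal G$, and
$$\mathcal V_{g(a\cdot)}(x)=a^{-3/2}\mathcal V_g(ax),\qquad\mathcal V_{-\beta\log|\cdot|}(x)=\frac{4x^{3/2}}{3\pi\sqrt\beta}.\tag{11}$$

The first input says that $\mathcal V$ is the edge profile of every equilibrium problem that we shall meet.

**Lemma 6.** *Let $g\in\mathcal G\cap C^2$, and let $V\in C^2(\mathbb R)$ satisfy $0<\sup V''\le A^2\inf V''$. Let $\rho$ be a finite measure with compact support in $[0,\infty)$, let $\ell>0$, and let $m:=\rho([0,\ell])>0$. Suppose that $g*\rho+V$ agrees a.e. on $(-\infty,\ell)$ with a convex function that is constant on $(0,\ell)$. Then $\ell^2\inf V''\le C(\lambda,\Lambda)\,m$, and there is $c\asymp m\ell^{-3/2}$ with*
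$$\rho([0,x])=c\,\mathcal V(x)\big(1+\mathcal O((x/\ell)^\delta)\big),\qquad0<x\le\ell.$$

This is a one-dimensional form of the boundary regularity for inhomogeneous kernels developed by Ros-Oton and Weidner [RW]. We need it for measures and with no bound on the mass beyond $\ell$, so we prove it in Appendix A.

The second input is the characterization of Airy$_\beta$ by loop equations. It is due to Bourgade and Huang for rational $\beta$ and to Riabov for all $\beta$. We use it only in Proposition 10.

**Proposition 7** ([BH, Theorem 1.11], [Ri, Theorem 2.11]). *Let $\beta>0$. Let $(\xi_j)$ be a random configuration on $\mathbb R$ with $\sum_j(1+\xi_j^2)^{-1}<\infty$, let $s_0$ be a real random variable, and put*
$$s(z)=s_0+\sum_j\Big(\frac1{\xi_j-z}-\frac{\xi_j}{1+\xi_j^2}\Big),\qquad\Pi(z)=s(z)^2+\frac{2-\beta}\beta s'(z).$$
*Suppose that $s(z)$ has moments of all orders for $z\notin\mathbb R$, and that for all $q\ge0$ and $z,w_1,\dots,w_q\notin\mathbb R$,*
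$$\mathbb E\Big[(\Pi(z)-z)\prod_{l=1}^qs(w_l)+\frac2\beta\sum_{l=1}^q\partial_{w_l}\frac{s(z)-s(w_l)}{z-w_l}\prod_{l'\ne l}s(w_{l'})\Big]=0.\tag{12}$$
*Then $(\xi_j)$ is the Airy$_\beta$ process.*

Since $g$ is not a logarithm, the Stieltjes transform satisfies no closed equation at finite $n$, and we argue by energy instead. Conditionally on the remaining particles, the first $k$ particles are close to an equilibrium measure. By Lemma 6 this measure has an edge coefficient $c_k$. The coefficients at neighbouring scales describe the same particles, so they agree up to a factor $1+\mathcal O(k^{-\delta})$. These errors are summable over dyadic scales, however irregularly $g$ varies, and so the macroscopic coefficient survives down to the scale of single particles. The Brascamp–Lieb inequality then fixes the position of the edge. Loop equations are used only after the limit has been taken.

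Conditioning on exterior particles and exploiting convexity are ideas from [BEY], and were used for Riesz gases in [Bo]. Energy estimates iterated over scales were developed for Coulomb gases in [Le, AS].

## 3. Rigidity at the Edge

### Conditional equilibrium measures

Fix an edge system and $2\le k\le n$. Given $(y_j)_{j>k}$, the first $k$ particles have density proportional to $e^{-H_k}$ on $\{z_1<\dots<z_k<y_{k+1}\}$, where
$$H_k(z)=\sum_{i<j\le k}(g+h)(z_i-z_j)+\sum_{i\le k}W_k(z_i),$$
$$W_k=W+\sum_{k<j\le n}h(\cdot-y_j)+\sum_{j>k}g(\cdot-y_j).$$
By (8), $H_k(z)-\sum_{i<j\le k}g(z_i-z_j)$ has Hessian at least $A^{-1}n^{-1/3}$. Let $\sigma_k$ minimize
$$\mathcal E_k(\sigma)=\frac12\iint(g+h)(s-t)\,d\sigma(s)d\sigma(t)+\int W_k\,d\sigma$$
among measures of mass $k$ on $(-\infty,y_{k+1})$ with finite second moment.

With $\vartheta=\sup(h'')_-$, the function $h(t)+\vartheta t^2/2$ is nonnegative and $W_k(t)-k\vartheta t^2/2$ is uniformly convex. Hence the usual direct method [ST, Chapter I] gives a minimizer. It is unique, because $\mathcal E_k$ is strictly convex in the quantile function. Its support is a compact subset of $(-\infty,y_{k+1})$. For some constant $u_0$, the potential $U=(g+h)*\sigma_k+W_k$ satisfies $U\ge u_0$ a.e. on that half-line and $U\le u_0$ on the support.

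On each interval complementary to the support, $U$ is strictly convex. By monotone convergence it is continuous up to the endpoints that lie in the support. A gap would therefore give $U<u_0$ on an interval, so the support is an interval $[e_k,e_k+\ell_k]$. For the same reason $U$ decreases to $u_0$ on $(-\infty,e_k)$.

Thus Lemma 6 applies, after a translation, to
$$\rho=\sigma_k+\sum_{j>k}\delta_{y_j},\qquad V=W+h*\sigma_k+\sum_{k<j\le n}h(\cdot-y_j).$$
Let $c_k$ be the resulting coefficient, and let $Y:(0,k)\to\mathbb R$ be the quantile function of $\sigma_k$. Using (10) we obtain
$$\begin{gathered}c_k\asymp k\ell_k^{-3/2},\qquad n^{-1/3}\ell_k^2\lesssim k,\qquad Y(p)-e_k\asymp\ell_k(p/k)^{2/3},\\ Y(p)-e_k=\gamma(p/c_k)\big(1+\mathcal O((p/k)^\delta)\big).\end{gathered}\tag{13}$$
These estimates hold for every exterior configuration. The numbers $c_n$ and $e_n$ are deterministic.

### Comparison on one scale

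Call $y$ *$k$-good* if $H_k(y_1,\dots,y_k)\le\min H_k+4k$. Convexity, together with dilation by the factor $2$ about the minimizer, shows that the conditional expectation of $\exp(\frac12(H_k-\min H_k))$ is at most $2^k$. Hence
$$\mathbb P(y\text{ is not }k\text{-good})\le e^{-k}.\tag{14}$$

**Lemma 8.** *There is $k_0$ with the following property. Let $k_0\le k\le n$, let $y$ be $k$-good, and put $m=\lceil k^{4/5}\rceil$.*

*a) For $5m\le j\le k/2$,*
$$y_j-y_{2m}=\gamma(j/c_k)\Big(1+\mathcal O\big((m/j)^{2/3}+(j/k)^\delta\big)\Big).$$

*b) We have $y_{\lceil k/2\rceil}-y_1\lesssim k^3\ell_k$, and $y_{i+1}-y_i\ge e^{-Ck}\ell_k$ for $i<k$.*

*c) There are $p_i\in(i-1,i)$ with $\sum_{i\le k}(y_i-Y(p_i))^2\lesssim n^{1/3}k\log k$.*

*Proof.* Let $z$ minimize $H_k$, and put $L=z_k-z_1$. Write $w_{ij}=w_j-w_i$ and $\Theta(t)=t-1-\log t$. Since $g+\lambda\log$ is convex on $(0,\infty)$, expansion about $z$ gives, for every configuration $w$,
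$$H_k(w)-H_k(z)\ge\lambda\sum_{i<j\le k}\Theta(w_{ij}/z_{ij})+\frac{n^{-1/3}}{2A}|w-z|^2.\tag{15}$$

We first show that the points of $z$ are separated. The function $V_*=W_k+\sum_{j\le k}h(\cdot-z_j)$ satisfies $V_*''\ge A^{-1}n^{-1/3}$. Summing the equations $\partial_iH_k(z)=0$ over $i\le l$ yields
$$S_l:=\sum_{i\le l<j\le k}|g'(z_{ij})|=-\sum_{i\le l}V_*'(z_i).$$
So $S_l$ is concave in $l$, with $S_0=S_k=0$, and therefore $\max_lS_l\le k\min_{0<l<k}S_l$. Moreover,
$$\sum_lS_l(z_{l+1}-z_l)=\sum_{i<j}z_{ij}|g'(z_{ij})|\le\Lambda k^2.$$
Thus $\max_lS_l\le\Lambda k^3/L$. As $S_l\ge\lambda/(z_{l+1}-z_l)$, $V_*'(z_1)=-S_1$ and $V_*'(z_k)=S_{k-1}$, we find
$$z_{l+1}-z_l\gtrsim Lk^{-3},\qquad\sup_{[z_1,z_k]}|V_*'|\lesssim k^3/L,\qquad n^{-1/3}L^2\lesssim k^3.\tag{16}$$

Spread each $\delta_{z_i}$ uniformly over a subinterval of $[z_1,z_k]$ that contains $z_i$ and has length $\eta=Lk^{-5}$. By (16), each $g$-interaction of two distinct points changes by $\mathcal O(k^{-2})$. Each point acquires a self-energy of at most $\frac12g(L)+C\log k$. The terms involving $h$ and $W_k$ change by at most $k\eta\sup_{[z_1,z_k]}|V_*'|+(k\eta)^2\sup|h''|=\mathcal O(1)$. Hence
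$$\mathcal E_k(\sigma_k)\le H_k(z)+\tfrac k2g(L)+Ck\log k.$$

Now let $p_i$ be independent and uniform on $(i-1,i)$, and put $Y_i=Y(p_i)$. The mean of $H_k(Y_1,\dots,Y_k)$ equals $\mathcal E_k(\sigma_k)$ minus the self-energies of the $k$ cells. By (8) and (13) these add up to at least $\frac k2g(\ell_k)-Ck$. So we can fix the $p_i$ such that
$$H_k(Y_1,\dots,Y_k)-H_k(z)\le\tfrac{\Lambda k}2\log_+(\ell_k/L)+Ck\log k.\tag{17}$$
By (13), a fixed proportion of all pairs has $Y_{ij}\gtrsim\ell_k$, whereas $z_{ij}\le L$. Since $\Theta\ge0$ and $\Theta(t)\ge t/2-1$, the inequalities (15) and (17) force $\ell_k\lesssim L$. The right side of (17) is therefore $\mathcal O(k\log k)$. Applying (15) to $(Y_i)$ and to $y$, we get c) and
$$\sum_{i<j\le k}\Theta(Y_{ij}/z_{ij})\lesssim k\log k,\qquad\sum_{i<j\le k}\Theta(y_{ij}/z_{ij})\lesssim k.\tag{18}$$

Call a pair $(i,j)$ regular if both ratios in (18) are within $k^{-1/5}$ of $1$. At most $Ck^{7/5}\log k<m^2$ pairs are irregular. Hence any two disjoint blocks of $m$ indices are joined by a regular pair. Use this for the blocks $(m,2m]$ and $[j,j+m)$, and for the blocks $[2m,3m)$ and $(j-m,j]$. By monotonicity,
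$$(1-Ck^{-1/5})\big(Y(j-m)-Y(3m)\big)\le y_j-y_{2m}\le(1+Ck^{-1/5})\big(Y(j+m)-e_k\big).$$
Together with (10) and (13), this gives a).

The terms with $i=1$ and $j\ge k/2$ in (18) show that $y_{\lceil k/2\rceil}-y_1\lesssim L$. For a regular pair, (16) gives $L\lesssim k^3z_{ij}\lesssim k^3\ell_k$. Finally, (18) gives $y_{i,i+1}\ge e^{-Ck}z_{i,i+1}$, and $z_{i,i+1}\gtrsim k^{-3}\ell_k$. This proves b). $\square$

### Passage through the scales

Let $K$ be the least integer $\ge k_0$ such that $y$ is $k$-good for all $k\in[K,n]$. By (14), $\mathbb P(K>k)\le2e^{-k}$ for $k\ge k_0$. We enlarge $k_0$ where necessary.

**Proposition 9.** *If $K\le n/2$, then $c_k=c_n(1+\mathcal O(k^{-\delta}))$ for $K\le k\le n$, and*
$$y_j-y_1=\gamma(j/c_n)\Big(1+\mathcal O\big(j^{-\delta}+(j/n)^\delta+K^4j^{-2/3}\big)\Big),\qquad1\le j\le n/2.\tag{19}$$
*If $n\to\infty$ and $c_n$ stays bounded away from $0$, then $y_1-e_n=o(n^{2/3})$ in probability.*

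*Proof.* Let $K\le k\le k'\le\min(2k,n)$, and let $m,m'$ be the corresponding block lengths, so that $m\le m'\le2m$. Lemma 8 a) gives $y_{2m'}-y_{2m}\le y_{5m}-y_{2m}\lesssim\gamma(m/c_k)$. Now apply Lemma 8 a) to both $k$ and $k'$ with $j=\lfloor k^{9/10}\rfloor$. We get $\gamma(j/c_k)=\gamma(j/c_{k'})(1+\mathcal O(k^{-\delta}))$. By (10), $c_{k'}/c_k=1+\mathcal O(k^{-\delta})$. Multiplication along dyadic scales proves the first claim.

For $K\le j\le n/2$, use Lemma 8 a) with $k=\min(n,\lfloor j^{10/9}\rfloor)$. This gives an index $j'\le4j^{8/9}\le j/2$ such that
$$y_j-y_{j'}=\gamma(j/c_n)\big(1+\mathcal O(j^{-\delta}+(j/n)^\delta)\big).$$
Repeat with $j'$ in place of $j$ until the index drops below $K$. The later increments add up to $\mathcal O(c_n^{-2/3}j^{16/27})$. What remains is at most $y_K-y_1\lesssim c_n^{-2/3}K^4$, by Lemma 8 b) with $k=2K$. The last bound also covers $j<K$. This proves (19).

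By Lemma 8 c) with $k=n$, some $i\le\sqrt n$ has $|y_i-Y(p_i)|^2\lesssim n^{5/6}\log n$. For this $i$, both $y_i-y_1$ and $Y(p_i)-e_n$ are $\mathcal O(c_n^{-2/3}(n^{1/3}+K^4))$. The last claim follows. $\square$

## 4. Limit Points of the Edge Process

In this section we consider a sequence of edge systems with
$$n\to\infty,\qquad g=g_n\to g_\infty\text{ in }\mathcal G,\qquad c_n\to c\in(0,\infty).$$
We translate each system so that $\mathbb Ey_1=0$. Constants may now also depend on $c$. We write $\langle x\rangle=1+|x|$, and call a sequence of random variables *controlled* if it is bounded in $L^p$ for every $p<\infty$.

### Concentration

The variable $D=1+\max_{j\le n/2}(y_j-y_1)j^{-2/3}$ is controlled. Indeed, $D\lesssim K^4$ on $\{K\le n/2\}$, and the complement has exponentially small probability. On the complement we use that $y_{\lfloor n/2\rfloor}-y_1$ is positive and has a log-concave law with median $\mathcal O(n^{2/3})$, so each of its $L^p$ norms is $\mathcal O(n^{2/3})$.

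We claim that
$$w\cdot\nabla^2H\,w\ge\lambda\sum_{i<j\le n}\frac{(w_i-w_j)^2}{(y_i-y_j)^2}+\frac{n^{-1/3}}A|w|^2\gtrsim D^{-2}\sum_ii^{-1/3}w_i^2.$$
To prove the second inequality, let $q_l$ be the quadratic mean of $w$ over the block $[2^l,2^{l+1})$, and let $l_0$ be maximal with $2^{l_0+1}\le n/2$. Keeping only pairs from adjacent blocks, we bound the middle expression from below by a constant times
$$D^{-2}\Big(\sum_{l<l_0}2^{2l/3}(q_l-q_{l+1})^2+2^{2l_0/3}q_{l_0}^2\Big).$$
By telescoping and Young's inequality, the bracket is $\gtrsim\sum_{l\le l_0}2^{2l/3}q_l^2$. The remaining indices are of order $n$ and are covered by the term $n^{-1/3}|w|^2$. This proves the claim.

The Brascamp–Lieb inequality $\operatorname{Var}F\le\mathbb E[\nabla F\cdot(\nabla^2H)^{-1}\nabla F]$ [BL] now gives, for Lipschitz $F$ and $p=2$,
$$\|F-\mathbb EF\|_p\le C_p\Big\|D\Big(\sum_ii^{1/3}|\partial_iF|^2\Big)^{1/2}\Big\|_p.\tag{20}$$
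Applying it to powers of $F-\mathbb EF$ and using Hölder's inequality extends (20) to $p=4,8,\dots$. In particular $y_1$ is controlled.

By (19) and monotonicity, $y_j-y_1\ge j^{2/3}/C-CK^4$ for all $j\le n$. Hence there is a controlled $Z\ge D+K$ with
$$\langle y_j\rangle\ge j^{2/3}/Z\qquad\text{for all }j\le n.\tag{21}$$
It also follows that any fixed points satisfy $y_{n+1}\ge\mathbb Ey_n\gtrsim n^{2/3}$.

### The renormalized force

Choose $C^1$ functions $r_n$, converging locally uniformly to some $r$, with
$$|r_n'(x)|\lesssim\langle x\rangle^{-2},\qquad|r_n(x)-g_n'(-x)|\lesssim x^{-2}\quad\text{for }|x|\ge1.$$
In general we cut off $g_n'(-x)$ smoothly near $0$. If $g_\infty=-\beta\log|\cdot|$, we instead interpolate between $r(x)=\beta x/(1+x^2)$ on $|x|\le R_n$ and $g_n'(-x)$ on $|x|\ge2R_n$. Here $R_n\to\infty$ so slowly that $|g_n'(-x)-\beta/x|\le x^{-2}$ for $1\le|x|\le2R_n$.

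Put
$$V=W+\sum_{j\le n}h(\cdot-y_j)+\sum_{j>n}g(\cdot-y_j),\qquad\Phi=V'(0)+\sum_{j\le n}r_n(y_j).$$
On bounded sets $V''=\mathcal O(n^{-1/3})$. So for $y_i$ in a bounded set,
$$\partial_iH=\Phi-r_n(y_i)+\sum_{j\le n,\,j\ne i}\big(g_n'(y_i-y_j)-r_n(y_j)\big)+\mathcal O(n^{-1/3}).\tag{22}$$

For $\psi\in C_c^\infty(\mathbb R)$, large $n$, and $F\in C^1$ with polynomially bounded gradient, integration by parts gives
$$\mathbb E[FM_\psi]=\mathbb E\sum_i\psi(y_i)\partial_iF,\qquad M_\psi:=\sum_i\big(\psi(y_i)\partial_iH-\psi'(y_i)\big).\tag{23}$$
By (21) and (22), up to an error $\mathcal O_\psi(n^{-1/3}Z^{3/2})$,
$$M_\psi=\sum_i\big((\Phi-r_n(y_i))\psi(y_i)-\psi'(y_i)\big)+\sum_{i<j}B_\psi(y_i,y_j),\tag{24}$$
where
$$B_\psi(x,x')=(\psi(x)-\psi(x'))g_n'(x-x')-\psi(x)r_n(x')-\psi(x')r_n(x).$$
With $\|\psi\|=\sup_x(\langle x\rangle^3|\psi(x)|+\langle x\rangle^4|\psi'(x)|)$, we have
$$|B_\psi(x,x')|\lesssim\|\psi\|\,\langle x\rangle^{-2}\langle x'\rangle^{-2}.\tag{25}$$
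For $|x|\le|x'|\le2|x|+2$, this holds for each of the three terms. For $|x'|>2|x|+2$, it follows from $|g_n'(x-x')-r_n(x')|\lesssim\langle x\rangle\langle x'\rangle^{-2}$. By (21), the $(i,j)$ term of (24) is thus $\mathcal O(\|\psi\|Z^4(ij)^{-4/3})$.

Since $|\partial_j\Phi|\lesssim Z^2j^{-4/3}$, (20) shows that $\Phi-\mathbb E\Phi$ is controlled. In (23), take $F=1$ and a fixed $\psi\ge0$ with $\mathbb E\psi(y_1)\ge1/2$ for all $n$. Then (24) gives $\mathbb E\Phi=\mathcal O(1)$. So $\Phi$ is controlled.

We may therefore pass to a subsequence along which $(\Phi,Z,y_1,y_2,\dots)$ converges in distribution. We call the limit of $(y_j)$ a *limit point*, and keep the same letters for the limiting variables. By Lemma 8 b) and Proposition 9, a limit point satisfies, almost surely,
$$y_1<y_2<\cdots,\qquad\mathcal V_{g_\infty}(y_j)/j\to1/c.\tag{26}$$
It also satisfies (21) and $\mathbb Ey_1=0$.

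### Identification in the logarithmic case

**Proposition 10.** *Let $g_\infty=-\beta\log|\cdot|$ and $c^*=(2c/\sqrt\beta)^{2/3}$. For every limit point, $(\mathbb E\mathfrak a_1-c^*y_j)_j$ is the Airy$_\beta$ process.*

*Proof.* Define
$$s_n(z)=\frac\Phi\beta+\sum_{j\le n}\Big(\frac1{y_j-z}-\frac{y_j}{1+y_j^2}\Big).$$
For $z\notin\mathbb R$ this is controlled. It converges, jointly with the other variables, to the corresponding infinite sum $s(z)$. Moreover,
$$\partial_js_n(z)=-(y_j-z)^{-2}+\mathcal O\big(\langle y_j\rangle^{-2}\mathbf 1_{\{|y_j|>R_n\}}+n^{-4/3}\big).$$
By (21) and dominated convergence, the error term contributes nothing to the limits of (20) and (23). For $\eta\ge1$ we have $|y_j-i\eta|\gtrsim(\eta+j^{2/3})/Z$. Hence (20) and direct summation give
$$\|s(i\eta)-\mathbb Es(i\eta)\|_2\lesssim\eta^{-1},\qquad|s(i\eta)|\lesssim|\Phi|+Z^2\eta^{1/2},\qquad|s'(i\eta)|\lesssim Z^2\eta^{-1/2}.\tag{27}$$

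Take $F=\prod_ls_n(w_l)$ in (23) and let $n\to\infty$. This is justified by (21), (25) and (26). In the limit, (23) holds with $F=\prod_ls(w_l)$, with $\partial_js(w)$ read as $-(y_j-w)^{-2}$, and with $M_\psi$ given by (24) for $g_\infty$ and $r$. By a cutoff and (25), the identity extends to all smooth complex $\psi$ with $\|\psi\|<\infty$.

We apply it to $\psi(x)=\sum_{a=1}^3\theta_a/(x-z_a)$, where $z_a\notin\mathbb R$ and $\sum_a\theta_a=\sum_a\theta_az_a=0$. Then
$$M_\psi=\frac\beta2\sum_a\theta_a\Pi(z_a),$$
with $\Pi$ as in Proposition 7. Indeed, for finitely many points and $\psi=(x-z)^{-1}$, the expression (24) equals $\frac\beta2(\Pi(z)-s_\infty^2)$, where $s_\infty=(\Phi-\sum_jr(y_j))/\beta$. The constant cancels in the linear combination, and we can then let the number of points tend to infinity.

It follows that
$$G(z):=\mathbb E\Big[\Pi(z)F+\frac2\beta\sum_l\sum_j\frac1{(y_j-z)(y_j-w_l)^2}\prod_{l'\ne l}s(w_{l'})\Big]$$
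has vanishing second divided differences. So $G$ is a single affine function on $\mathbb C\setminus\mathbb R$. The case $F=1$ shows that $\mathbb E\Pi(z)$ is affine, and conjugation shows that its coefficients are real.

By (27), the affine function $G(z)-\mathbb E\Pi(z)\,\mathbb EF$ is $\mathcal O(\eta^{-1/2})$ at $z=i\eta$. Hence it vanishes identically.

By (11) and (26), $\#\{j:y_j\le x\}\sim\frac2{3\pi}(c^*x)^{3/2}$ as $x\to\infty$. Summation by parts gives $s(i\eta)\sim-(c^*)^{3/2}\sqrt{-i\eta}$ almost surely. With (27) and dominated convergence, we obtain $\mathbb E\Pi(z)=(c^*)^3(y_*-z)$ for some $y_*\in\mathbb R$.

Consequently $w\mapsto-s(y_*-w/c^*)/c^*$ satisfies (12). It has the form required in Proposition 7, with $\xi_j=c^*(y_*-y_j)$. So $(\xi_j)$ is the Airy$_\beta$ process, and $\mathbb Ey_1=0$ gives $c^*y_*=\mathbb E\mathfrak a_1$. $\square$

### A limit point determines the interaction

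For $g\in\mathcal G$ put
$$J_g(y)=2g'(y_1-y_2)+\sum_{j\ge3}\big(g'(y_1-y_j)-g'(y_2-y_j)\big).$$
Let $y$ be a random increasing sequence with $\mathbb E\sum_j\langle y_j\rangle^{-2}<\infty$. Call it *balanced for $g$* if
$$\mathbb E[\zeta J_g]=\mathbb E[(\partial_1-\partial_2)\zeta]$$
for all $m\ge3$ and all $\zeta\in C_c^\infty(\{y_1<\dots<y_m\})$. If $y$ is balanced for $g$ and $a>0$, then $((y_j-d)/a)_j$ is balanced for $g(a\,\cdot)$.

**Proposition 11.** *Every limit point is balanced for $g_\infty$ and for no other element of $\mathcal G$. Its first entry is not almost surely constant.*

*Proof.* Integrate by parts in the direction $\partial_1-\partial_2$. The term $\Phi$ in (22) cancels, and (21) allows us to pass to the limit. So the limit point is balanced for $g_\infty$.

For $t_1,t_2\ge0$, let $Ty=(y_1-t_1,y_2-t_2,y_3,\dots)$ and $\Omega_\varepsilon=\{y_2-t_2>y_1-t_1+\varepsilon\}$. We claim that in the limit
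$$\mathbb P(y\in E)=0\quad\Longrightarrow\quad\mathbb P(y\in\Omega_0,\ Ty\in E)=0.\tag{28}$$
Fix $\varepsilon>0$. Integrating (22) along the segment from $y$ to $Ty$ shows that the variables $(H(Ty)-H(y))\mathbf 1_{\Omega_\varepsilon}$ are tight. The map $T$ preserves Lebesgue measure. So for every $\varepsilon'>0$ there is $C$ such that, for all large $n$ and all $F$ with values in $[0,1]$,
$$\mathbb E[F(Ty);\Omega_\varepsilon]\le e^C\,\mathbb EF(y)+\varepsilon'.$$
As $\Omega_\varepsilon$ is open, this inequality passes to the limit for continuous $F$ depending on finitely many coordinates. It then extends to all measurable $F$ with values in $[0,1]$ by approximation. This proves (28). The choice $t_1=1$, $t_2=0$ shows that $y_1$ is not constant.

Suppose that the limit point is also balanced for $g$. Then $\mathbb E[\zeta(J_g-J_{g_\infty})]=0$ for all $\zeta$, so $J_g=J_{g_\infty}$ almost surely. By (28), almost surely $J_g(Ty)=J_{g_\infty}(Ty)$ for all rational $t_1,t_2\ge0$ with $y\in\Omega_0$.

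Let $t_1,t_2\to\infty$ with $t=t_1-t_2$ fixed. The sums over $j\ge3$ are bounded by a multiple of $\sum_{j\ge3}(y_j-y_2+t_2)^{-2}$, which tends to $0$. Thus $g'$ and $g_\infty'$ agree at $y_1-y_2-t$ for every rational $t>y_1-y_2$. These points are dense in $(-\infty,0)$, so $g=g_\infty$. $\square$

## 5. Proofs of the Main Results

*Preparation for Theorems 1 and 3.* For Theorem 1, use (7) with $\varepsilon<\alpha_Q-\alpha_\varphi$. For Theorem 3, take $g=-\log\varphi_N$ and $h=0$.

Suppose first that $Q''$ is bounded. Then $y_j=-N^{2/3}x_{(j)}$ is an edge system with $n=N$ and no fixed points. Its data are
$$g_N=g(N^{-2/3}\cdot),\qquad h(N^{-2/3}\cdot),\qquad W=NQ(-N^{-2/3}\cdot).$$
The measure $\sigma_N$ is $N$ times the image of $\mu$. Since $\mathcal E_N$ is stationary under dilation about the mean of $\sigma_N$, we have $N^2\lesssim N^{2/3}\ell_N^2$. With (13) this gives $\ell_N\asymp N^{2/3}$ and $c_N\asymp1$. So Section 4 applies along a subsequence of any subsequence. Proposition 9 and its mirror image show that the distances of $x_{(1)}$ and $x_{(N)}$ from the endpoints of $\operatorname{supp}\mu$ tend to $0$ in probability.

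We now remove the bound on $Q''$. By Lemma 6, the length of $\operatorname{supp}\mu$ has a bound $R$ that does not involve $\sup Q''$. Stationarity under translation gives $\int Q'\,d\mu=0$, so the support contains the minimum point $x_Q$ of $Q$. For general $Q$, let $I=[x_Q-R-1,x_Q+R+1]$. Define $\tilde Q$ by $\tilde Q=Q$ on $I$ and $\tilde Q''=\min(Q'',\max_IQ'')$. Then $\tilde Q\le Q$, and so the equilibrium measure of $\tilde Q$ is also the unique one of $Q$.

The law $P_{N,Q}^\varphi$ arises from $P_{N,\tilde Q}^\varphi$ by a weight that is at most $1$ and equals $1$ on $I^N$. Since $P_{N,\tilde Q}^\varphi(I^N)\to1$, the total variation distance of the two laws tends to $0$. We may thus assume that $Q''$ is bounded.

*Proof of Theorem 1.* By (11) and Lemma 6, the number
$$c_N=\lim_{t\downarrow0}\mu([b-t,b])/\mathcal V_g(t)=:c$$
does not depend on $N$.

Assume (ii). By compactness of $\mathcal G$, we have $g(a\,\cdot)\to-\beta\log|\cdot|$ in $\mathcal G$ as $a\downarrow0$. By (11),
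$$\mathcal V_g(t)=t^{3/2}\mathcal V_{g(t\cdot)}(1)\sim\frac{4t^{3/2}}{3\pi\sqrt\beta}.$$
This is (3) with $c^*=(2c/\sqrt\beta)^{2/3}$. Proposition 10 gives (4) with $b_N=\mathbb Ex_{(1)}-\mathbb E\mathfrak a_1/(c^*N^{2/3})$. Since $x_{(1)}\to b$ in probability, $b_N\to b$. In particular (i) holds.

Assume (i), and let $\xi$ be the limit of $((b_N-x_{(j)})/a_N)_j$. In terms of the centred variables of Section 4, this sequence is $((y_j-d_N)/\tilde a_N)_j$, with $\tilde a_N=a_NN^{2/3}$ and suitable $d_N$. Consider any subsequence along which $g_N\to g_\infty$ and $y$ converges to a limit point. Both $\xi_1$ and $y_1$ are nondegenerate. So the convergence of types theorem gives $\tilde a_N\to a\in(0,\infty)$ and $d_N\to d\in\mathbb R$ along this subsequence.

By Proposition 11, $g_*:=g_\infty(a\,\cdot)$ is the only element of $\mathcal G$ for which $\xi$ is balanced. Hence $g_*$ does not depend on the subsequence. By (11) and (26),
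$$\mathcal V_{g_*}(\xi_j)/j\to a^{-3/2}/c\qquad\text{almost surely}.$$
So $a$ does not depend on the subsequence, and neither does $g_\infty=g_*(\cdot/a)$.

Therefore $g(N^{-2/3}\cdot)$ converges in $\mathcal G$. Ratios of consecutive scales tend to $1$, so $g(t\,\cdot)$ converges as $t\downarrow0$. Its limit is invariant under all dilations, and hence equals $-\beta\log|\cdot|$ with $\beta\in[\lambda,\Lambda]$. This is (ii). $\square$

*Proof of Theorem 3.* Part a) follows from (20) and Proposition 11.

Condition (5) says that $g_N\to-\beta\log|\cdot|$ in $\mathcal G$. If it holds, apply Proposition 10 along subsequences on which $c_N$ converges. This gives the Airy$_\beta$ limit with $a_N^{-1}=(2c_NN/\sqrt\beta)^{2/3}$.

For the converse, enlarge $[\lambda,\Lambda]$ so that it contains $\beta$. Propositions 10 and 11, applied to $\varphi=|t|^\beta$, show that $(-\mathfrak a_j)_j$ is balanced for $-\beta\log|\cdot|$. As in the preceding proof, every limit point $g_\infty$ of $(g_N)$ then satisfies $g_\infty(a\,\cdot)=-\beta\log|\cdot|$ for some $a>0$. Hence $g_\infty=-\beta\log|\cdot|$, which gives (5). $\square$

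*Proof of Theorem 4.* The particles at a small fixed distance from the edge will supply the missing convexity. Use (7), and let $M=\sup|h''|+\sup_{[b-1,b+1]}|Q''|$. By (6), choose $d\in(0,1)$ with
$$\frac\lambda4\int_{t<b-2d}(b-t)^{-2}\,d\mu(t)>2M+1.$$
Let $0<\varepsilon<\mu((b-d/4,b])$ and $n=\lfloor\varepsilon N\rfloor$, and condition on $(x_{(j)})_{j>n}$. With probability tending to $1$, we have $x_{(n+1)}>b-d/4$, and the function
$$Q_N=Q+\frac1N\sum_{j>n}h(\cdot-x_{(j)})+\frac1N\sum_{j:\,x_{(j)}<b-2d}g(\cdot-x_{(j)})$$
satisfies $M+1\le Q_N''\le M+\Lambda d^{-2}$ on $[b-d,b+d]$. Extend $Q_N$ from this interval to $\mathbb R$ with the same bounds. Take the particles $x_{(j)}\ge b-2d$ with $j>n$ as fixed points. After rescaling we obtain an edge system, with $A$ independent of $N$. Call its law $\tilde P$.

On $\{x_{(1)}\le b+d\}$, the density of $\tilde P$ is proportional to the true conditional density. For $i\ge0$ let
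$$p_i=\tilde P\big(x_{(1)}-b+d/4\in(id/2,(i+1)d/2]\big).$$
These numbers sum to $1$. They form a log-concave sequence, because $x_{(1)}$ has a log-concave law under $\tilde P$. Since $x_{(1)}\to b$ under the true law, $p_1/p_0\to0$ in probability, and log-concavity then forces $p_0\to1$. So the total variation distance between $\tilde P$ and the true conditional law tends to $0$ in probability.

Next we show that $c_n$ converges. For $\theta\in(0,1/2)$ outside a countable set, $x_{(1)}-x_{(\lfloor\theta n\rfloor)}$ converges in probability to $t_\theta$, where $b-t_\theta$ is the upper $\theta\varepsilon$-quantile of $\mu$. We have $t_\theta>0$ because $\mu(\{b\})=0$. For small $\theta$, (19) and (11) give
$$c_n=\frac{\theta\varepsilon}{\mathcal V_g(t_\theta)}\big(1+\mathcal O(\theta^\delta)+o(1)\big)$$
in probability. Let $N\to\infty$ and then $\theta\to0$. It follows that $\theta\varepsilon/\mathcal V_g(t_\theta)$ has a limit $c\in(0,\infty)$, and that $c_n\to c$ in probability. By monotonicity $\mu([b-t,b])\sim c\,\mathcal V_g(t)$, which is (3) as before.

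Along a subsequence of any subsequence, these convergences in probability hold almost surely. Proposition 10, applied to the laws $\tilde P$, now gives (4) with $b_N=\tilde{\mathbb E}x_{(1)}-\mathbb E\mathfrak a_1/(c^*N^{2/3})$. $\square$

## Appendix A. The Edge Profile of Equilibrium Measures

Let $X$ be the Lévy process of Section 2, and write $\nu=g''$. Two integrations by parts, using $g'(\infty)=0$, show that for $f\in C_c^\infty$
$$(g*f)''(x)=\mathcal Af(x):=\text{p.v.}\int\big(f(x+t)-f(x)\big)\nu(t)\,dt.$$
Let $\tau_r$ be the exit time of $X$ from $(0,r)$. We use three known facts, for $0<x<r$.

- $\mathbb E_x\tau_r$ is comparable to $v(\min(x,r-x))\,v(r)$, with absolute constants [GR, Proposition 3.5].
- $v$ is invariant for $X$ killed on leaving $(0,\infty)$ ([Si, Theorem 2]; see also [BGR]). By optional stopping, $v(x)=\mathbb E_xv(X_{\tau_r})$.
- On $[r,\infty)$, the law of $X_{\tau_r}$ has density $P_r(x,z)=\mathbb E_x\int_0^{\tau_r}\nu(z-X_t)\,dt$. This is the Ikeda–Watanabe formula. There is no atom at $r$, because the ladder height process has drift $\lim_{s\to\infty}\kappa(s)/s=0$ [Ber, Theorem VI.19].

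It follows that
$$\mathbb E_x\tau_r\asymp v(x)\sqrt r,\qquad P_r(x,z)\asymp v(x)\sqrt r\,z^{-2}\qquad\text{for }x\le r/2,\ z\ge2r.\tag{29}$$

*Proof of Lemma 6.* By (11) and linearity we may assume $\ell=m=1$. For $R\le1$, let $\rho_R$ be the restriction of $\rho$ to $[0,R]$, and put $f_R(x)=V''(x)+\int_{z>R}\nu(z-x)\,d\rho(z)$. The hypothesis says that, as distributions,
$$\mathcal A\rho_R+f_R\ge0\ \text{ on }(-\infty,R),\qquad\mathcal A\rho_R+f_R=0\ \text{ on }(0,R).\tag{30}$$
Let $F=\inf V''+\int_{z>1}z^{-2}\,d\rho(z)$.

*Step 1: $\rho$ has a density bounded by $C(1+F)$ on $[0,1/2]$.* We use a touching argument as in [CS]. Let $w\ge0$ be a mollification of $\rho_1$ at a small scale. Then $\int w=1$, and $\mathcal Aw\ge-CF$ on $[-3/4,3/4]$. Put $d(x)=9/16-x^2$, and let $x_0$ maximize $d\cdot w$ on this interval. We may assume that the maximum is positive. Write $d_0=d(x_0)$ and $w_0=w(x_0)$.

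For $|t|\le d_0/4$, the function $p(t)=w_0d_0/d(x_0+t)$ satisfies $p(t)\ge w(x_0+t)$, $p\ge w_0/2$ and $|p''|\lesssim w_0/d_0^2$. In this range write $w-w_0=(p-w_0)-(p-w)$, and keep the last term only for $|t|\le\theta d_0$, where $0<\theta\le1/4$. This gives
$$-CF\le\mathcal Aw(x_0)\le\frac{Cw_0}{d_0}-\frac\lambda{(\theta d_0)^2}(\theta d_0w_0-1)+\frac C{d_0^2}.$$
For a small fixed $\theta$ we obtain $d_0w_0\lesssim1+F$, uniformly in the mollification.

*Step 2: for $r\le1/4$ and a.e. $x\in(0,r)$,*
$$\rho(x)=\mathbb E_x\int_0^{\tau_r}V''(X_t)\,dt+\int_{z>r}P_r(x,z)\,d\rho(z).\tag{31}$$
Apply Dynkin's formula to $w=\rho_{1/2}*\chi$, where $\chi$ is a mollifier at scale $\varepsilon$. If $\chi$ is supported in $[0,\varepsilon]$, then $w$ vanishes on $(-\infty,0]$, and (30) gives
$$w(x)\le\mathbb E_x[w(X_{\tau_r});X_{\tau_r}\ge r]+\mathbb E_x\int_0^{\tau_r}(f_{1/2}*\chi)(X_t)\,dt.$$
If $\chi$ is supported in $[-\varepsilon,0]$, then the equality in (30) and $w\ge0$ give the reverse inequality. In both cases $w\to\rho_{1/2}$ boundedly and a.e., by Step 1. The exit law is absolutely continuous on $[r,\infty)$, so we may let $\varepsilon\to0$. This yields (31).

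*Step 3: $\rho\asymp v$ near $0$.* Take $r=1/4$ in (31) and integrate over $(0,1/8)$. By (29), $F\le C(\lambda,\Lambda)$, which proves the first assertion of the lemma. By Step 1 there is a constant $r_0\le1/4$ with $\rho([0,2r_0])\le1/2$. Hence $\rho((2r_0,1])\ge1/2$.

Now use (31) with $r=r_0$ and $x\le r_0/2$. By (29), the first term and the part $z>2r_0$ are together comparable to $v(x)$. The part $r_0<z\le2r_0$ is $\mathcal O(v(x))$, since $\rho\lesssim v$ there and $v(x)=\mathbb E_xv(X_{\tau_{r_0}})$. So $q:=\rho/v\asymp1$ on $(0,r_0/2)$. Set $q=1$ on $[r_0/2,\infty)$.

*Step 4: decay of the oscillation.* For $x\le r/2$, the function $\pi_r(x,z)=P_r(x,z)v(z)/v(x)$ is a probability density on $(r,\infty)$. It is comparable to $\sqrt r\,z^{-3/2}$ for $z\ge2r$. For $r\le r_0/4$, (31) becomes
$$q(x)=\int q(z)\,\pi_r(x,z)\,dz+\mathcal O(\sqrt r).$$
Any two of these densities have common mass at least a constant $\varepsilon_0>0$ on $[2r,4r]$. Let $\omega(r)$ be the essential oscillation of $q$ on $(0,r)$. For a power of two $L\ge4$, we obtain
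$$\omega(r/2)\le(1-\varepsilon_0)\,\omega(Lr)+C\sum_{i\ge0}(2^iL)^{-1/2}\omega(2^{i+1}Lr)+C\sqrt r.$$
Let $\delta\le1/4$, let $r$ be dyadic, and suppose that $\omega(s)\le Bs^\delta$ for all dyadic $s\ge r$. Then the right side is at most
$$Br^\delta L^\delta\big(1-\varepsilon_0+C'L^{-1/2}\big)+C\sqrt r.$$
Choose first $L$ large, then $\delta$ small, then $B$ large. The last expression is then at most $B(r/2)^\delta$. Since $q$ is bounded, the induction starts, and $\omega(r)\lesssim r^\delta$ for all $r$.

Thus $q(x)=c+\mathcal O(x^\delta)$ for some $c\asymp1$. Integration gives the lemma for $x\le r_0/2$. For larger $x$ the claim only says that $\rho([0,x])/(c\mathcal V(x))$ is bounded, which is clear. $\square$
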